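\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diver}{div}

\title[Hamiltonian vector fields with a one-sided bound]{Uniqueness of integral curves for Hamiltonian vector fields under a one-sided bound on the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

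\begin{document}

\begin{abstract}
We prove that Hamilton's equations on $\T^d$ have exactly one solution for almost every initial datum whenever the negative part of the Hessian of the Hamiltonian is in $L^1_tL^{d,1}_x$. The positive part can be any measure, so the vector field is only $BV$ and may jump. The result covers all convex Hamiltonians and their differences. For these we also prove the endpoint $p=1$ logarithmic stability estimate, simultaneously for all integral curves, and deduce an exponential lower bound on the mixing scale. Uniqueness and the exponential bound both fail for general $BV$ fields. We show that the exponent $d$ cannot be lowered, and that uniqueness is lost under an arbitrarily small widening of the convexity cone.
\end{abstract}

\maketitle

\noindent{\sc MSC (2020): 34A12 - 34A36 - 35Q49 - 37J06 - 26B25.}

\section{Introduction}

We study Hamilton's equations on the torus $\T^d=\R^d/\Z^d$, with $d=2d'\ge2$,
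\begin{equation}\label{ode}
\dot\gamma(t)=J\nabla H(t,\gamma(t)),\qquad \gamma(0)=x,\qquad
J=\begin{pmatrix}0&I_{d'}\\-I_{d'}&0\end{pmatrix},
\end{equation}
and the associated Liouville equation
\begin{equation}\label{pde}
\partial_t\rho+\diver(\rho J\nabla H)=0,\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
for Hamiltonians $H:[0,1]\times\T^d\to\R$ whose gradient is not Lipschitz. Since $\nabla H$ will be allowed to jump, we read \eqref{ode} in the sense of Filippov.

\begin{definition}\label{d:curve}
Suppose that $H(t,\cdot)$ is Lipschitz for a.e.\ $t$. Let $\partial H(t,y)$ be the convex hull of the limits of $\nabla H(t,y_j)$ as $y_j\to y$. An \emph{integral curve} is an absolutely continuous curve with $\dot\gamma(t)\in J\partial H(t,\gamma(t))$ for a.e.\ $t$.
\end{definition}

The set $\partial H(t,y)$ does not change if the points $y_j$ are required to avoid a given null set \cite[Theorem 2.5.1]{Cl}. It is the usual subdifferential when $H$ is convex. When $H$ is $C^1$, integral curves are the classical solutions of \eqref{ode}.

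By the theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{A04,A08}, if $\nabla H\in L^1_tBV_x$ there is a unique \emph{regular Lagrangian flow} $X$. This means that $X(\cdot,x)$ solves \eqref{ode} for a.e.\ $x$ and that every map $X(t,\cdot)$ preserves the Lebesgue measure. The theory does not say whether $X(\cdot,x)$ is the only solution issuing from a typical point $x$.

For Sobolev fields that question is now well understood. Almost everywhere uniqueness holds when the gradient of the field is in $L^r$ with $r>d$, by Caravenna and Crippa \cite{CC}, or in the Lorentz space $L^{d,1}$, by Bru\`e, Colombo and De Lellis \cite{BCDL}. It fails for $r<d$ \cite{BCDL,PS,Ku}. Giri and Sorella \cite{GS} showed that the Hamiltonian structure alone does not restore it. For $d\ge4$ and $r<d-1$ they built an autonomous $H\in W^{2,r}$ for which uniqueness and conservation of energy fail on a set of positive measure.

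We show that for Hamiltonian fields the higher integrability is needed on one side of the Hessian only.

\begin{definition}\label{d:class}
Let $0\le g\in L^1([0,1]\times\T^d)$. We write $H\in\cS(g)$ if $H=H_1-H_2$, where $H_1,H_2\in L^1([0,1];W^{1,1}(\T^d))$ and, for a.e.\ $t$,
\begin{equation}\label{onesided}
D^2H_i(t,\cdot)\ge-g(t,\cdot)\,I\quad\text{in the sense of distributions},\qquad i=1,2.
\end{equation}
\end{definition}

The main case is $H_2=0$. Nothing is assumed on the positive part of $D^2H_i$, which can be a singular measure. Recall that $\|g\|_{L^{d,1}}=\int_0^\infty|\{g>s\}|^{1/d}ds$ and that $L^r(\T^d)\subset L^{d,1}(\T^d)$ for $r>d$.

\begin{theorem}\label{t:ode}
Let $H\in\cS(g)$ with $g\in L^1([0,1];L^{d,1}(\T^d))$. Then $H(t,\cdot)$ is Lipschitz for a.e.\ $t$, and for a.e.\ $x\in\T^d$ the only integral curve starting at $x$ is $X(\cdot,x)$. If $H$ is autonomous, it is constant along this curve.
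\end{theorem}

The same principle holds for the Liouville equation.

\begin{theorem}\label{t:pde}
Let $H\in\cS(g)$ and $p\in[1,\infty]$. Assume that $g\in L^1_tL^{d,1}_x$, or that $g\in L^1_tL^r_x$ with
\begin{equation}\label{range}
\frac1r+\frac{d-1}{dp}<1.
\end{equation}
Let $\rho\in L^\infty_tL^p_x$ be a nonnegative distributional solution of \eqref{pde} with $\rho_0\in L^p$ and $\rho\nabla H\in L^1$. Then $\rho(t,\cdot)=X(t,\cdot)_\#\rho_0$ for a.e.\ $t$.
\end{theorem}

With the whole Hessian in $L^r$, this is proved in \cite{BCDL}. That result was recently extended to signed solutions by Colombo and Sorella \cite{CS} and by Huysmans \cite{Hu}; we treat nonnegative solutions only. For $d=2$ the examples of Bru\`e, Colombo and Kumar \cite{BCK} are Hamiltonian, and they show that \eqref{range} is optimal up to the case of equality.

Our next result is quantitative. Crippa and De Lellis \cite{CDL} bounded the logarithm of the separation of trajectories by the $L^1_tW^{1,p}_x$ norm of the field, for $p>1$. It follows that such fields mix at most exponentially fast. Bressan \cite{Br} conjectured the same mixing bound for $p=1$. It is known for gradients in the Hardy space and for rotations of squares \cite{HSSS}, and for shear flows \cite{Co}. For general $BV$ fields Huysmans and Said \cite{HS} obtained a bound of tower type, and Bou-Rabee and Cooperman \cite{BRC} have recently disproved the conjecture. We prove that the endpoint estimate is true for differences of semiconvex Hamiltonians, in every dimension and with no curve discarded. Here and below $|x-y|$ also denotes the distance on $\T^d$.

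\begin{theorem}\label{t:log}
Let $H\in\cS(\lambda)$, where $\lambda=\lambda(t)$ depends only on time, and let $K=\int_0^1\lambda\,dt$. Let $\cF$ be any nonempty family of integral curves on $[0,1]$, and set $\delta(t,x)=\inf_{\gamma\in\cF}|x-\gamma(t)|$. There is $V\ge0$ with $\int_{\T^d}V\le C_dK$ such that, for a.e.\ $x$,
\[
\delta(t,X(t,x))\le e^{V(x)}\,\delta(s,X(s,x))\qquad\text{for all }s,t\in[0,1].
\]
\end{theorem}

\begin{corollary}\label{c:mix}
Let $H$ and $K$ be as in Theorem \ref{t:log}.
\begin{itemize}
\item[(i)] For all $t,R\in(0,1]$ there is $W\ge0$ with $\int_{\T^d}W\le C_dK$ such that, for a.e.\ $x$ and every integral curve $\gamma$,
\[
|\gamma(0)-x|<\frac{R}{4\sqrt d}\,e^{-W(x)}\quad\Longrightarrow\quad|\gamma(t)-X(t,x)|<R.
\]
\item[(ii)] Let $E=\{0\le x_1<1/2\}$. The density $X(1,\cdot)_\#\mathbf 1_E$ vanishes on some ball of radius $\frac18e^{-C_dK}$. In particular, mixing $E$ to scale $\eps$ in the sense of \cite{Br} requires $K\ge C_d^{-1}\log\frac1{8\eps}$.
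\end{itemize}
\end{corollary}

The cost $K$ is a quantity of $L^1$ type: the trace of the nonnegative measure $D^2H_i+\lambda I$ has mass $d\lambda$. It dominates the $L^1_tBV_x$ norm of the field, and by \cite{BRC} it cannot be replaced by that norm. For a shear $H=f(k\cdot x)$, splitting $f''$ into positive and negative parts shows that one can take $\lambda=\frac12\|D^2H\|_{L^1}$. So (ii) contains the bound of \cite{Co} for mean-zero shears, and it allows any number of shears to act at the same time. The dual velocity of the periodic planar semigeostrophic equations (see \cite{CF} for this system) has a Hamiltonian in $\cS(1)$, whatever the density.

Since uniqueness is a local matter, we also obtain the following statement.

\begin{corollary}\label{c:local}
Let $\Omega\subset\R^d$ be open and let $H:\Omega\to\R$ be locally a difference of convex functions. For a.e.\ $x\in\Omega$, any two integral curves with $\gamma(0)=x$ agree on their common interval of definition. In particular:
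\begin{itemize}
\item[(i)] Let $\mathcal K\subset\R^d$ be any convex body with $0$ in its interior. The characteristics of $\partial\mathcal K$, that is, the integral curves of the gauge of $\mathcal K$, are unique through $\mathcal H^{d-1}$-a.e.\ point of $\partial\mathcal K$.
\item[(ii)] Consider a control system $\dot q=f(q,a)$ with running cost $L(q,a)$ and a compact set of controls $a$. Assume that $f$, $L$ and their first two derivatives in $q$ are continuous. Then a.e.\ initial state and costate issues at most one normal Pontryagin extremal.
\end{itemize}
\end{corollary}

Extremals can branch in a chaotic way, as shown in \cite{ZLH}. Part (ii) says that branching is always confined to a null set of initial data.

Almost everywhere uniqueness under other one-sided conditions was studied by Caldiroli and Treu \cite{CT} for gradient inclusions. Lions and Seeger \cite{LS1,LS2} treated one-sided Lipschitz fields and coordinate-wise increasing fields. The planar field generated by $H=|x_1+x_2|$ belongs to none of these classes.

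Finally, the hypothesis of Theorem \ref{t:ode} is sharp in two respects: the exponent $d$ cannot be lowered, and the cone of nonnegative matrices cannot be widened. We write $|M|$ for the operator norm of a matrix.

\begin{theorem}\label{t:sharp}
Let $\eps>0$ and let $d$ be even.
\begin{itemize}
\item[(i)] There is $H\in C^1([0,1]\times\T^d)$, belonging to $L^\infty_tW^{2,r}_x$ for every $r<d$, such that
\begin{equation}\label{cone}
D^2H\ge-\big(C+\eps|D^2H|\big)I\quad\text{a.e.}
\end{equation}
for some constant $C$, and such that at least two integral curves start at a.e.\ point.
\item[(ii)] If $d\ge4$, there is an autonomous $H\in C^1\cap W^{2,1}(\T^d)$ satisfying \eqref{cone} for which uniqueness fails on a set of positive measure.
\end{itemize}
\end{theorem}

The logarithmic functional that we use goes back to \cite{CDL}. For a $BV$ field it counts the measure $D^2H$ once at every scale. Three ideas remove this loss.
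\begin{itemize}
\item Since $J$ is skew, the distance between two curves at $x$ and $y$ is affected only by the component of $\nabla H(y)-\nabla H(x)$ that is \emph{tangent} to the sphere through $y$ centred at $x$. Under a one-sided bound, this component is essentially controlled by the part of $D^2H$ strictly inside the sphere.
\item We compare a trajectory with the nearest member of a whole family of curves. The ball then contains no member of the family, and a given point lies well inside such balls at only boundedly many scales.
\item For convex functions we also control the mass close to the sphere, with a power gain. The part that matters sits where the gradient is almost radial, and a given point has this property only for centres in a thin cone.
\end{itemize}

\section{Preliminary lemmas}

\subsection{Notation and the flow}
Functions and measures on $\T^d$ are identified with periodic ones on $\R^d$. Constants $C,c$ depend only on $d$ unless we say otherwise. For $v\ne0$ let $P_v$ be the orthogonal projection onto $v^\perp$. Since $Jv\cdot v=0$,
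\begin{equation}\label{skew}
|J\xi\cdot v|\le|P_v\xi|\,|v|\qquad\text{for all }\xi\in\R^d.
\end{equation}

Let $H\in\cS(g)$. For a.e.\ $t$, the distribution $D^2H_i+gI$ is a nonnegative matrix-valued measure whose trace has mass $d\|g(t,\cdot)\|_{L^1}$. Hence
\begin{equation}\label{mass}
\mu_t:=|D^2H_1(t,\cdot)|+|D^2H_2(t,\cdot)|\quad\text{satisfies}\quad\mu_t(\T^d)\le C\|g(t,\cdot)\|_{L^1}.
\end{equation}
Thus $J\nabla H$ is a divergence-free field in $L^1_tBV_x$, and the measure-preserving flow $X$ exists \cite{A04,A08}.

A point is \emph{regular} at time $t$ if it is a Lebesgue point of both $\nabla H_i(t,\cdot)$. At such points we always use the Lebesgue values. By Fubini's theorem, for a.e.\ $x$ the point $X(t,x)$ is regular for a.e.\ $t$.

We will also use the following fact. If $\phi$ is the minimum of finitely many absolutely continuous functions $\phi_i$, then $\phi$ is absolutely continuous and $\phi'=\phi_i'$ a.e.\ on $\{\phi=\phi_i\}$. In particular, the distance between two curves in $\T^d$ can be differentiated using nearest lifts.

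\subsection{Approximate monotonicity}

\begin{lemma}\label{l:mono}
Let $b\le3$, $\nabla h\in BV(B_b)$ and $D^2h\ge-gI$, with $0\le g\in L^1(B_b)$. Let $y\in B_b$ be a Lebesgue point of $\nabla h$, and set $\mathcal I(y)=\int_{B_b}g(z)|z-y|^{1-d}dz$. If $B_\tau(z_0)\Subset B_b$, $\tau\le\ell$ and $|z_0-y|\le\ell$, then
\begin{equation}\label{mono}
\nabla h(y)\cdot(z_0-y)\le2\ell\fint_{B_\tau(z_0)}|\nabla h|+C\ell\,(\ell/\tau)^d\,\mathcal I(y).
\end{equation}
Moreover,
\begin{equation}\label{interior}
\Big|\nabla h(y)-\fint_{B_b}\nabla h\Big|\le C(b-|y|)^{-d}|D^2h|(B_b)+C\,\mathcal I(y).
\end{equation}
\end{lemma}

\begin{proof}
If $h$ and $g$ are smooth, integration along the segment from $y$ to $z$ gives
\[
\nabla h(y)\cdot(z-y)\le\nabla h(z)\cdot(z-y)+|z-y|\int_0^{|z-y|}g\Big(y+s\frac{z-y}{|z-y|}\Big)ds.
\]
Average over $z\in B_\tau(z_0)\subset B_{2\ell}(y)$, using polar coordinates around $y$ for the last term. This gives \eqref{mono}. The general case follows by convolution with a standard mollifier $\phi_\eta$, because $|\cdot|^{1-d}*\phi_\eta\le C|\cdot|^{1-d}$.

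For \eqref{interior}, subtract a linear function so that $\fint_{B_b}\nabla h=0$. Apply \eqref{mono} with $\ell=\tau=(b-|y|)/3$ and $z_0=y+\ell e$, where $e$ is any unit vector. The Poincar\'e inequality concludes the proof.
\end{proof}

\subsection{Riesz potentials}
For $0\le g\in L^1(\T^d)$, $x\ne y$ in $\R^d$ and $R=|x-y|$, set
\[
G(x,y)=\frac1R\int_{B_{3R}(x)}g(z)\big(|z-x|^{1-d}+|z-y|^{1-d}\big)dz.
\]
The next lemma is the estimate behind the asymmetric Lusin--Lipschitz inequalities of \cite{BCDL}. We include its short proof.

\begin{lemma}\label{l:riesz}
We have $G(x,y)\le a(x)+w(y)$ for all $x\ne y$, where $a,w:\T^d\to[0,\infty]$ are Borel functions that can be chosen as follows.
\begin{itemize}
\item[(i)] If $g\in L^{d,1}$, then $w=0$ and $\|a\|_{L^1}\le C\|g\|_{L^{d,1}}$.
\item[(ii)] If $g\in L^r$, $1<r\le d$ and $1\le q<\frac{r(d-1)}{d-r}$, then $\|a\|_{L^1}+\|w\|_{L^q}\le C_{q,r}\|g\|_{L^r}$.
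\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ be the Hardy--Littlewood maximal operator.

(i) For every measurable $E\subset\R^d$ we have $\int_E|z-y|^{1-d}dz\le C|E|^{1/d}$. Therefore
\[
G(x,y)\le a(x):=C\int_0^\infty\big(M\mathbf 1_{\{g>s\}}(x)\big)^{1/d}ds.
\]
The weak $(1,1)$ inequality gives $\int_{\T^d}(M\mathbf 1_E)^{1/d}\le C|E|^{1/d}$ for $E\subset\T^d$, and the claim follows.

(ii) By homogeneity assume $\|g\|_{L^r}=1$; constants may now depend on the exponents. Choose $s\in(1,r)$ so close to $r$ that $q_s:=\frac{dr-s}{d-s}\ge q$. Set $A=(Mg^s)^{1/s}(x)$ and $B=Mg(y)$. The part of $G$ with pole at $x$ is at most $CMg(x)$. Following Hedberg \cite{He}, split the other part at $|z-y|=\theta R$ and use H\"older's inequality on the outer region. The result is at most $C(\theta B+\theta^{1-d/s}A)$. Optimizing in $\theta$ and applying Young's inequality, we bound it by
\[
CA^{s/d}B^{1-s/d}\le CA^r+CB^{r/q_s}.
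\]
Take $a=C\big(Mg+(Mg^s)^{r/s}\big)$ and $w=C(Mg)^{r/q_s}$, and apply the maximal theorem.
\end{proof}

Since $a$ and $w$ are given by explicit formulas, they are jointly measurable when $g$ depends on time.

\section{Tangential estimates on a single ball}

The first estimate holds for any $g$. The mass near the sphere and outside it appears with a small factor.

\begin{lemma}\label{l:soft}
Let $H=H_1-H_2$ satisfy \eqref{onesided} at a fixed time, and let $\mu$ be as in \eqref{mass}. Let $0<\ell\le1/2$ and $\tau=\ell^2/4$. For all regular points $x\ne y$ in $\R^d$, with $R=|x-y|$,
\begin{equation}\label{soft}
\frac{|P_{y-x}(\nabla H(y)-\nabla H(x))|}{R}\le C\ell\,\frac{\mu(\overline B_{3R}(x))}{R^d}+C_\ell\Big(\frac{\mu(\overline B_{(1-\tau)R}(x))}{R^d}+G(x,y)\Big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $h=H_i$. After translating, rescaling and subtracting a linear function, we may assume that $x=0$, $R=1$ and $\nabla h(0)=0$. Write $G=G(0,y)$. Apply \eqref{interior} on $B_3$ at the points $0$ and $y$, and on $B_{1-\tau}$ at the point $0$. Together with the Poincar\'e inequality, this gives
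\[
|\nabla h(y)|\le C(\mu(B_3)+G),\qquad\int_{B_{1-\tau}}|\nabla h|\le C(\mu(B_{1-\tau})+G).
\]
Let $e\perp y$ be a unit vector and let $z_0=(1-\ell^2)y+\frac\ell2e$. Then $|z_0-y|\le\ell$ and $|z_0|^2\le1-\ell^2$, so that $B_\tau(z_0)\subset B_{1-\tau}$. By \eqref{mono},
\[
\tfrac\ell2\,\nabla h(y)\cdot e\le\ell^2|\nabla h(y)|+C_\ell\Big(\int_{B_{1-\tau}}|\nabla h|+G\Big).
\]
Divide by $\ell$ and insert the two previous bounds.
\end{proof}

For convex functions we can dispense with the first term of \eqref{soft}. Fix $\beta=\beta(d)$ with
\begin{equation}\label{beta}
\frac{d-1}{2d-1}<\beta<\frac12,\qquad\text{so that}\qquad\kappa:=\beta+(2\beta-1)(d-1)>0.
\end{equation}
For $k\ge1$ let $s_k=2^{-k}$ and $r_k=1-s_k$.

\begin{lemma}\label{l:convex}
There are $A\ge1$ and $k_0\ge1$, depending only on $d$, with the following property. Let $h:\R^d\to\R$ be smooth and convex, and let
\[
E_k=\big\{z:\ 0<|z|\le r_{k+1},\ \ \nabla h(z)\ne0,\ \ |P_z\nabla h(z)|\le8As_k^\beta|\nabla h(z)|\big\}.
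\]
Then
\[
\Gamma:=\sup_{0<|y|<1}|P_y\nabla h(y)|\le A\max_{|y|\le r_{k_0}}|\nabla h(y)|+C\sum_{k\ge1}s_k^{\beta-(1-\beta)(d-1)}\int_{E_k}\Delta h.
\]
\end{lemma}

\begin{proof}
We may assume $\Gamma>0$. Set $m_k=\max_{|y|\le r_k}|\nabla h(y)|$ and $T(r)=r\max_{|y|=r}|P_y\nabla h(y)|$.

\emph{Step 1: comparison of neighbouring spheres.} Let $k\ge2$ and $r_{k-1}\le r\le r_k$. For orthonormal vectors $e,e'$ let $f_r(\vartheta)=h(r\cos\vartheta\,e+r\sin\vartheta\,e')$. Convexity gives $f_r''\ge-m_k$. We also have $|f_r-f_{r_{k-1}}|\le s_km_k$ and $|f_{r_{k-1}}'|\le T(r_{k-1})$. Hence, for $\vartheta>0$,
\[
\vartheta f_r'(0)-\tfrac12m_k\vartheta^2\le f_r(\vartheta)-f_r(0)\le\vartheta T(r_{k-1})+2s_km_k.
\]
Taking $\vartheta=2\sqrt{s_k}$ and maximizing over $e,e'$, we get $T(r)\le T(r_{k-1})+2\sqrt{s_k}\,m_k$. Since $r_1=1/2$ and $T(r_1)\le m_1/2$, summation yields
\begin{equation}\label{sqrt}
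\Gamma\le4\sum_{k\ge1}\sqrt{s_k}\,m_k.
\end{equation}

\emph{Step 2: choice of a depth.} The sequence $m_k$ is bounded, so some $k$ maximizes $s_k^\beta m_k$. Write $s=s_k$ and $m=m_k>0$. Since $\beta<1/2$, \eqref{sqrt} gives a constant $A=A(d)\ge1$ such that
\begin{equation}\label{dominant}
\Gamma+m_1\le As^\beta m.
\end{equation}
Fix $k_0$ with $As_{k_0}^\beta\le1/8$. If $k\le k_0$, then $\Gamma\le Am_{k_0}$ and we are done. Otherwise $\Gamma+m_1\le m/8$.

\emph{Step 3: a cap of mass.} Pick $y=r\omega_0$, with $|\omega_0|=1$ and $r\le1-s$, such that $|\nabla h(y)|=m$. Then $r>1/2$, and the radial derivative satisfies $|\partial_rh(y)|\ge7m/8$. This derivative is nondecreasing along rays and is at least $-m/8$ at radius $1/2$. Hence $\partial_rh(y)\ge7m/8$, and the function
\[
D(\omega)=h\big((1-s/2)\omega\big)-h\big((1-s)\omega\big)
\]
satisfies $D(\omega_0)\ge7sm/16$. It is $2\Gamma$-Lipschitz for the geodesic distance on the unit sphere. By \eqref{dominant}, $D\ge5sm/16$ on the cap $\Sigma$ with centre $\omega_0$ and radius $s^{1-\beta}/(16A)$.

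For $\omega\in\Sigma$, convexity now gives $\partial_rh((1-s/2)\omega)\ge5m/8$, whereas $\partial_rh(\omega/2)\le m/8$. Consider the radii in $[1/2,1-s/2]$ at which $\partial_rh\ge m/8$ on this ray. The integral of $\partial_r^2h$ over these radii is at least $m/2$. The corresponding points $z$ lie in $E_k$, because
\[
|P_z\nabla h(z)|\le As^\beta m\le8As^\beta|\nabla h(z)|.
\]
Since $\Delta h\ge\partial_r^2h\ge0$, integration over $\Sigma$ gives $\int_{E_k}\Delta h\ge c\,m\,s^{(1-\beta)(d-1)}$. Combining this with \eqref{dominant} proves the lemma.
\end{proof}

\section{Summation over the scales}

\subsection{A tangential maximal inequality}
For a locally Lipschitz function $H$ and a.e.\ $x$, define
\[
\Theta_H(x,R)=\operatorname*{ess\,sup}_{y\in B_R(x)}\big|P_{y-x}\big(\nabla H(y)-\nabla H(x)\big)\big|.
\]

\begin{prop}\label{p:max}
Let $H=H_1-H_2$ on $\T^d$, with $D^2H_i\ge-\lambda I$ for a constant $\lambda\ge0$. For every $1$-Lipschitz function $\delta:\T^d\to(0,d]$,
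\[
\int_{\T^d}\frac{\Theta_H(x,\delta(x))}{\delta(x)}\,dx\le C\lambda.
\]
\end{prop}

The value $1$ of the Lipschitz constant is essential. If $H=|x_1|$ and $\delta=L|x_1|+\eta$ near $\{x_1=0\}$, with $L>1$, the integral diverges as $\eta\to0$.

\begin{proof}
By subadditivity we may assume $H_2=0$. If $H^j$ are mollifications of $H$, then $\nabla H^j\to\nabla H$ a.e., so $\Theta_H(x,R)\le\liminf_j\Theta_{H^j}(x,R)$ for a.e.\ $x$ and all $R$. By Fatou's lemma we may therefore assume that $H$ is smooth. The function $\bar H=H+\frac\lambda2|x|^2$ is convex on $\R^d$, and $\Theta_{\bar H}=\Theta_H$. The measure $\nu=\Delta\bar H\,dx$ is nonnegative and periodic, with mass $d\lambda$ per period, and it dominates $|D^2\bar H|$.

For $\sigma\in2^{\Z}$, cut the set $\{x\in[0,1)^d:\sigma\le\delta(x)<2\sigma\}$ by a grid of cubes of diameter $\sigma/2$. For each nonempty piece $Q$ pick $x_Q\in Q$, and set
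\[
Q^*=B_{3\sigma}(x_Q),\qquad h(z)=\bar H(z)-\nabla\bar H(x_Q)\cdot z,\qquad Q_k^*=Q^*\cap\{\delta\ge s_{k+1}\sigma\}.
\]
Because $\delta$ is $1$-Lipschitz,
\begin{equation}\label{depth}
\overline B_{r_{k+1}\delta(x)}(x)\subset Q_k^*\qquad\text{for all }x\in Q,\ k\ge1.
\end{equation}

Fix $x\in Q$. We have $\nabla h(x_Q)=0$ and $|x-x_Q|\le\delta(x)/2$. So \eqref{interior} with $g=0$, rescaled, and \eqref{depth} give
\[
|\nabla h|\le C\sigma^{1-d}\nu(Q_{k_0}^*)\qquad\text{on }\overline B_{r_{k_0}\delta(x)}(x).
\]
In particular this bounds $|\nabla h(x)|$. Applying Lemma \ref{l:convex} to $y\mapsto h(x+\delta(x)y)/\delta(x)$, we obtain
\begin{equation}\label{pointwise}
\frac{\Theta_H(x,\delta(x))}{\delta(x)}\le C\sigma^{-d}\Big(\nu(Q_{k_0}^*)+\sum_{k\ge1}s_k^{\beta-(1-\beta)(d-1)}\nu(E_k(x))\Big).
\end{equation}
Here $E_k(x)$ is the set of $z\in Q_k^*\setminus\{x\}$ with $\nabla h(z)\ne0$ and $|P_{z-x}\nabla h(z)|\le8As_k^\beta|\nabla h(z)|$.

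The function $h$ is the same for all $x\in Q$. For a fixed $z$, the condition $z\in E_k(x)$ confines $x$ to a double cone with vertex $z$, axis $\nabla h(z)$ and opening $Cs_k^\beta$. Hence
\[
|\{x\in Q:z\in E_k(x)\}|\le C\sigma^ds_k^{\beta(d-1)}.
\]
Integrate \eqref{pointwise} over $Q$. By Fubini's theorem and \eqref{beta},
\[
\int_Q\frac{\Theta_H(x,\delta(x))}{\delta(x)}\,dx\le C\sum_{k\ge1}s_k^\kappa\,\nu(Q_k^*)\le C\int_{Q^*}\Big(\frac{\delta(z)}\sigma\Big)^\kappa d\nu(z).
\]
For each $\sigma$ the balls $Q^*$ have bounded overlap, and $\delta\le5\sigma$ on them. Moreover, $\sum_{\sigma\ge\delta(z)/5}(\delta(z)/\sigma)^\kappa\le C$. All the balls lie in a cube whose size depends only on $d$, so summing over $Q$ and $\sigma$ gives the result.
\end{proof}

\subsection{A uniqueness criterion}
When $g$ is unbounded, the term $w(y)$ of Lemma \ref{l:riesz} has to be charged to the competing curve. We therefore use a weighted distance from a family of curves.

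\begin{prop}\label{p:unique}
Let $H\in\cS(g)$. Suppose that for a.e.\ $t$ the function $G$ associated with $g(t,\cdot)$ satisfies $G(x,y)\le a(t,x)+w(t,y)$, where $a,w\ge0$ are Borel and $a\in L^1([0,1]\times\T^d)$. Let $\cG$ be one of the following classes:
\begin{itemize}
\item[(I)] the absolutely continuous curves with $\int_0^1w(t,\gamma(t))\,dt<\infty$ such that, for a.e.\ $t$, the point $\gamma(t)$ is regular and $\dot\gamma(t)=J\nabla H(t,\gamma(t))$;
\item[(II)] all integral curves, provided that $w=0$ and $H(t,\cdot)$ is Lipschitz for a.e.\ $t$.
\end{itemize}
Then, for a.e.\ $x$, every $\gamma\in\cG$ with $\gamma(0)=x$ coincides with $X(\cdot,x)$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} Fix $L\in\N$, a rational $T\in(0,1]$, and a ball $B_b(z_0)\subset\T^d$ with rational centre and radius. Let $\cF$ be the set of $\gamma\in\cG$ with $\int_0^1w(t,\gamma(t))\,dt\le L$ and $\gamma(T)\in B_b(z_0)$. Let $S$ be the closure of $\{\gamma(0):\gamma\in\cF\}$, and let
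\[
N=\{x\in S:X(T,x)\notin B_{2b}(z_0)\}.
\]
If a curve of $\cG$ starts at $x$ and differs from $X(\cdot,x)$, then $x$ lies in one of these countably many sets $N$. So it suffices to prove $|N|=0$, and we may assume $\cF\ne\emptyset$.

\emph{Step 2: the functional.} Fix $\ell,\eta\in(0,1/2]$, and let $\tau$ and $C_\ell$ be as in Lemma \ref{l:soft}. Choose $\gamma_1,\dots,\gamma_n\in\cF$ whose initial points are $\eta$-dense in $S$. Set
\[
c_i(t)=C_\ell\int_t^1w(s,\gamma_i(s))\,ds\in[0,C_\ell L],\qquad
\varphi(t,x)=\min_i\Big[c_i(t)+\log\max\{\eta,|x-\gamma_i(t)|\}\Big].
\]
Then
\begin{equation}\label{gain}
\varphi(T,X(T,x))-\varphi(0,x)\ge\log(b/\eta)-C_\ell L\qquad\text{for }x\in N.
\end{equation}
For the least minimizing index $i$, write $R(t,x)=|x-\gamma_i(t)|$ and $c(t,x)=c_i(t)$. We claim that $\frac d{dt}\varphi(t,X(t,x))\le\Psi(t,X(t,x))$ for a.e.\ $(t,x)$, where
\[
\Psi(t,x)=\mathbf 1_{\{R>\eta\}}\Big[C\ell\,\frac{\mu_t(\overline B_{3R}(x))}{R^d}+C_\ell\frac{\mu_t(\overline B_{(1-\tau)R}(x))}{R^d}\Big]+C_\ell\,a(t,x),\qquad R=R(t,x).
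\]
At a.e.\ time with $R\le\eta$, the derivative equals $c_i'\le0$. At a.e.\ time with $R>\eta$, the claim in case (I) follows from \eqref{skew} and \eqref{soft}, since $c_i'$ cancels the term $C_\ell w(t,\gamma_i(t))$.

In case (II), replace $G$ by $a(t,x)$ in \eqref{soft}. The right-hand side is then upper semicontinuous in $y$, and the left-hand side is convex in the vector $\nabla H(y)$. So the inequality holds for every $y\ne x$, with any element of $\partial H(t,y)$ in place of $\nabla H(y)$. The claim follows as before.

\emph{Step 3: counting the scales.} Fix $t$ and drop it from the notation. By Fubini's theorem and periodicity,
\[
\int_{\T^d}\Psi\,dx=\int_{\T^d}\Big[C\ell\int_{D_z'}\frac{dx}{R(x)^d}+C_\ell\int_{D_z}\frac{dx}{R(x)^d}\Big]d\mu(z)+C_\ell\|a\|_{L^1(\T^d)},
\]
where
\begin{align*}
D_z'&=\{x\in\R^d:R(x)>\eta,\ |x-z|\le3R(x)\},\\
D_z&=\{x\in\R^d:R(x)>\eta,\ |x-z|\le(1-\tau)R(x)\}.
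\end{align*}
On $D_z'$ we have $\max\{\eta,|x-z|/3\}\le R(x)\le d$. So the first inner integral is at most $C\log(1/\eta)$.

The second inner integral is bounded independently of $\eta$. To see this, let $x,x'\in D_z$ with $R(x')\le\tau R(x)/4$. The curve that is optimal for $x'$ is at distance at most
\[
|x-z|+|z-x'|+R(x')\le(1-\tau/2)R(x)
\]
from $x$. Also $\eta<R(x')\le(1-\tau/2)R(x)$. Minimality at $x$ therefore gives
\[
c(x)\le c(x')+\log(1-\tau/2)\le c(x')-\tau/2.
\]
Now consider the points of $D_z$ at which $c$ lies in a given half-open interval of length $\tau/2$, and let $R_*$ be the supremum of $R$ over them. By what we just proved, they all satisfy $R\ge\tau R_*/4$. They also lie in $B_{R_*}(z)$. So they contribute at most $C\tau^{-d}$ to the integral. At most $1+2C_\ell L/\tau$ such intervals are needed to cover the range of $c$.

\emph{Step 4: conclusion.} Since $\Psi\ge0$ and $X$ preserves the measure, \eqref{gain}, \eqref{mass} and Step 3 give
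\[
|N|\big(\log(b/\eta)-C_\ell L\big)\le C\ell\log(1/\eta)\,\|g\|_{L^1}+C_{\ell,L}\big(\|g\|_{L^1}+\|a\|_{L^1}\big).
\]
Divide by $\log(1/\eta)$ and let $\eta\to0$ to get $|N|\le C\ell\|g\|_{L^1}$. The set $N$ does not depend on $\ell$, so $|N|=0$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{t:ode}}
As in the proof of Lemma \ref{l:riesz}(i), the potential $\mathcal I$ in \eqref{interior} is bounded by $C\|g(t,\cdot)\|_{L^{d,1}}$. Hence $H_i(t,\cdot)$ is Lipschitz for a.e.\ $t$. For a.e.\ $x$ and a.e.\ $t$, the point $X(t,x)$ is regular and $H(t,\cdot)$ is differentiable there. So $X(\cdot,x)$ is an integral curve, and in the autonomous case $\frac d{dt}H(X(t,x))=\nabla H\cdot J\nabla H=0$. Uniqueness follows from Lemma \ref{l:riesz}(i) and case (II) of Proposition \ref{p:unique}. \qed

\subsection{Proof of Theorem \ref{t:pde}}
If $g\in L^1_tL^{d,1}_x$, which includes the case $r>d$, we use Lemma \ref{l:riesz}(i). If $r\le d$, then \eqref{range} implies $r>1$, $p>1$ and $p'<\frac{r(d-1)}{d-r}$, and we use Lemma \ref{l:riesz}(ii) with $q=p'$. In both cases $a\in L^1$ and $\iint w\rho<\infty$.

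By Ambrosio's superposition principle \cite[Theorem 3.2]{A08}, there is a finite measure $\boldsymbol\eta$ on the absolutely continuous solutions of $\dot\gamma=J\nabla H(t,\gamma)$ whose marginal at time $t$ is $\rho(t,\cdot)\,dx$. Here we take the weakly continuous representative of $\rho$, so that the initial marginal is $\rho_0\,dx$. By Fubini's theorem, $\boldsymbol\eta$-a.e.\ curve belongs to class (I) of Proposition \ref{p:unique}. The initial marginal is absolutely continuous, so $\gamma=X(\cdot,\gamma(0))$ for $\boldsymbol\eta$-a.e.\ $\gamma$. Taking the marginal at time $t$ concludes the proof. \qed

\subsection{Proof of Theorem \ref{t:log}}
Choose a sequence $(\gamma_i)$ that is dense in $\cF$ for the uniform distance, and set
\[
\delta_n(t,x)=\frac1n+\min_{i\le n}|x-\gamma_i(t)|.
\]
Then $\delta_n(t,\cdot)$ is $1$-Lipschitz with values in $(0,d]$, and $\delta_n\to\delta$ pointwise.

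If $0<|y-x|<R$ and $\xi\in\partial H(t,y)$, the definition of $\partial H$ gives
\[
|P_{y-x}(\xi-\nabla H(t,x))|\le\Theta_{H(t)}(x,R).
\]
Apply this at the point $X=X(t,x)$, with $y$ the position of a nearest curve and $R=\delta_n(t,X)$. By \eqref{skew}, for a.e.\ $x$ and a.e.\ $t$,
\[
\Big|\frac d{dt}\log\delta_n(t,X)\Big|\le\frac{\Theta_{H(t)}(X,\delta_n(t,X))}{\delta_n(t,X)}.
\]
This also holds at a.e.\ time when $\delta_n=1/n$, because the left-hand side then vanishes.

Let $V_n(x)$ be the integral of the right-hand side over $[0,1]$. Since $X$ preserves the measure, Proposition \ref{p:max} gives $\int V_n\le CK$. Moreover, $\delta_n(t,X(t,x))\le e^{V_n(x)}\delta_n(s,X(s,x))$ for all $s,t$. By Fatou's lemma, $V=\liminf_nV_n$ has the required properties. \qed

\subsection{Proof of Corollary \ref{c:mix}}
(i) Partition $\T^d$ into cubes of side $1/n$, where $n=\lceil3\sqrt d/R\rceil\le4\sqrt d/R$. Select each cube independently with probability $1/2$. Let $V$ be the function given by Theorem \ref{t:log} for the family of integral curves that are in a selected cube at time $t$. If this family is empty, set $V=0$. There are finitely many outcomes, and we put $W=2^{3^d+1}\,\mathbb EV$.

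Suppose that $|\gamma(t)-X(t,x)|\ge R$. Then the cube containing $\gamma(t)$ is not among the $3^d$ cubes that touch the cube containing $X(t,x)$. With probability $2^{-3^d-1}$, the former is selected and none of the latter is. In that event $1/n\le e^{V(x)}|\gamma(0)-x|$. Hence $1/n\le e^{W(x)}|\gamma(0)-x|$, which proves (i).

(ii) Apply Theorem \ref{t:log} to the integral curves starting in $E$. The points at distance at least $1/8$ from $E$ form a set of measure $1/4$. A subset of positive measure satisfies $V\le4C_dK$. For a.e.\ point $x$ of this subset, no curve of the family ends in the open ball with centre $X(1,x)$ and radius $\frac18e^{-4C_dK}$. \qed

\subsection{Proof of Corollary \ref{c:local}}
Let $\Omega'\Subset\Omega$ be open. If $f$ is convex on a ball and $\chi\ge0$ is a smooth cutoff supported inside it, then $D^2(\chi f)\ge-\lambda I$ for some $\lambda$. By a partition of unity, $H$ agrees on $\Omega'$ with a difference of two compactly supported semiconvex functions. Periodize them with a large period, and rescale space and time. For each rational $T\ne0$, Theorem \ref{t:ode} then shows that a.e.\ $x$ issues at most one curve that stays in $\Omega'$ between times $0$ and $T$. Exhausting $\Omega$ by countably many sets $\Omega'$ proves the first statement.

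For (i), the gauge is convex and $1$-homogeneous. So $s\gamma(\cdot/s)$ is an integral curve whenever $\gamma$ is one and $s>0$. The exceptional set is therefore a Lebesgue-null cone, and it meets $\partial\mathcal K$ in an $\mathcal H^{d-1}$-null set.

For (ii), let $H_a(q,p)=p\cdot f(q,a)-L(q,a)$. The function $H=\max_aH_a$ is locally semiconvex. A normal extremal solves $\dot\gamma=J\nabla H_{a(t)}(\gamma)$, where $a(t)$ attains the maximum at $\gamma(t)$. Since $H_{a(t)}$ touches $H$ from below at that point, $\nabla H_{a(t)}(\gamma(t))\in\partial H(\gamma(t))$. So normal extremals are integral curves of $H$. \qed

\section{Non-uniqueness for almost convex Hamiltonians}

We follow Kumar's scheme \cite{Ku}, in which small sets placed at the centres of dyadic cubes are gathered one generation at a time. What is new is a building block that satisfies \eqref{cone}. We may assume $\eps<1/2$, and in this section constants may depend on $\eps$.

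\subsection{The building block}

\begin{lemma}\label{l:block}
Let $0<b\le1$. For all sufficiently small $\ell>0$ and every unit vector $e$, there is $F\in C_c^\infty(B_b)$ such that $F(x)-e\cdot x$ is radial on $\overline B_{\ell/2}$ and
\[
\|F\|_{C^1}\le C,\qquad|D^2F(x)|\le C/|x|,\qquad D^2F\ge-(1+\eps|D^2F|)I.
\]
The constant $C$ does not depend on $b$, $\ell$ or $e$.
\end{lemma}

\begin{proof}
Let $\Phi(x)=(1+|x|^2)^{(1-\eps)/2}$. The tangential eigenvalues of $D^2\Phi$ equal $(1-\eps)(1+|x|^2)^{-(1+\eps)/2}$. The radial eigenvalue is this number multiplied by $\frac{1-\eps|x|^2}{1+|x|^2}$. So $D^2\Phi\ge-\eps|D^2\Phi|I$ everywhere, and $D^2\Phi$ is positive definite on $\overline B_1$.

Take $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $\overline B_{1/2}$. For a large constant $\Lambda$, the function $\Phi_e=\Lambda\Phi+\chi(x)\,e\cdot x$ is convex on $B_1$. Hence $D^2\Phi_e\ge-\eps|D^2\Phi_e|I$ on $\R^d$. For $\ell\le b/2$ set
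\[
F(x)=\chi(x/b)\,\ell\,\Phi_e(x/\ell).
\]
On $B_{b/2}$ all the claims follow by scaling. Outside $B_{b/2}$ we have $F=\Lambda\ell^\eps\chi(x/b)(\ell^2+|x|^2)^{(1-\eps)/2}$, whose $C^2$ norm there is at most $1$ when $\ell$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}
\emph{Step 1: construction.} Let $k_1$ be large and $t_k=1/k$. Set $\ell_{k_1}=2^{-k_1^2}$. Given $\ell_k$, let $b_k=\ell_k/(8d)$. Choose $\ell_{k+1}\le\min\{b_k,2^{-(k+1)^2}\}$ so small that Lemma \ref{l:block} applies with $(b,\ell)=(b_k,\ell_{k+1})$. The \emph{core} of a dyadic cube of side $2^{-k}$ is the concentric closed ball of radius $\ell_k/2$. Let $\zeta_k$ increase smoothly from $0$ to $1$, with $\zeta_k'$ supported in $(t_{k+1},t_k)$ and $|\zeta_k^{(j)}|\le Ck^{2j}$ for $j\le3$.

Consider a dyadic cube of side $2^{-k}$ and centre $z$. For each $\omega\in\{\pm1\}^d$, let
\[
v=(2b_k-2^{-k-2})\omega,\qquad\alpha(t)=z+2^{-k-2}\omega+\zeta_k(t)v.
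\]
The path $\alpha$ runs from the centre of a child cube to $z+2b_k\omega$. Take $F$ from Lemma \ref{l:block} with $Je=v/|v|$, and form the function
\[
\zeta_k'(t)\,|v|\,F(x-\alpha(t)).
\]
Its support stays inside the child cube. Let $\psi_k$ be the sum of these functions over all cubes of side $2^{-k}$ and all $\omega$, and let $\psi=\sum_{k\ge k_1}\psi_k$. All the summands have disjoint supports in space-time.

\emph{Step 2: regularity.} Since $\|\psi_k\|_{C^1_{t,x}}\le Ck^42^{-k}$, we have $\psi\in C^1$. For $k_1$ large, $|\dot\alpha|\le1$, $|\partial_t\psi|\le1/8$ and $t_{k_1}\le1/2$. We extend $\psi$ to be $1$-periodic in $t$. For $1\le r<d$,
\[
\|D_x^2\psi_k(t,\cdot)\|_{L^r}^r\le C_r2^{kd}b_k^{d-r},
\]
which is bounded in $k$. So $\psi\in L^\infty_tW^{2,r}_x$. By Lemma \ref{l:block}, $D_x^2\psi\ge-(1+\eps|D_x^2\psi|)I$.

On the support of each summand, the space-time Hessian equals $Z^T(D_x^2\psi)Z+O(k^62^{-k})$. Here $Z(s,\xi)=\xi-s\dot\alpha$, so $|Z|^2\le2$. Therefore $\psi\in W^{2,1}(\T^{1+d})$ and
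\begin{equation}\label{spacetime}
D_{t,x}^2\psi\ge-\big(C+2\eps|D_{t,x}^2\psi|\big)I\quad\text{a.e.}
\end{equation}

\emph{Step 3: non-uniqueness.} During $[t_{k+1},t_k]$, the field $J\nabla\psi$ on $\overline B_{\ell_{k+1}/2}(\alpha(t))$ is $\dot\alpha$ plus a field tangent to the spheres around $\alpha(t)$. So the flow carries the core of each child cube along $\alpha$. It ends inside the core of the parent, because $2b_k\sqrt d+\ell_{k+1}/2<\ell_k/2$.

Given $x$, choose nested dyadic cubes $Q_k\ni x$. The solution that starts from the centre of $Q_n$ at time $t_n$ is in the core of $Q_k$ at time $t_k$, for $k_1\le k\le n$. Let $n\to\infty$. The Arzel\`a--Ascoli theorem gives an integral curve $\gamma_x$ with $\gamma_x(0)=x$ that is in the core of $Q_k$ at time $t_k$ for every $k\ge k_1$.

Let $X^n$ be the smooth measure-preserving flow of $\sum_{k\le n}\psi_k$. If $\gamma_x$ is the only integral curve from $x$, then $X^n(\cdot,x)\to\gamma_x$. In that case, for each $k$ and all large $n$, the point $X^n(t_k,x)$ is within distance $\ell_k$ of the centre of a cube of side $2^{-k}$. By Fatou's lemma, the set of such $x$ has outer measure at most $C2^{kd}\ell_k^d$. This tends to $0$ as $k\to\infty$, which proves (i) with $H=\psi$.

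\emph{Step 4: the autonomous example.} Let $d\ge4$, and construct $\psi$ in dimension $d-2$ with $\eps/2$ in place of $\eps$. Let $(q,p)$ be one pair of conjugate coordinates on $\T^d$, and let $x'$ denote the others. Take $f\in C^\infty(\T)$ with $f(p)=p$ for $|p|\le1/4$, and set
\[
H(x',q,p)=f(p)+\psi(q,x').
\]
Then $H\in C^1\cap W^{2,1}$, and \eqref{cone} follows from \eqref{spacetime}.

Consider initial data with $|p|<1/8$ and $-1/2<q<0$. Since $|\dot p|\le1/8$, we have $\dot q=1$ on $[0,1]$. The component $x'$ is at rest until $q=0$. Afterwards it can follow any integral curve of $\psi$, with $q$ as the time variable, and $q$ passes $t_{k_1}$ before time $1$. By Step 3, almost every such datum issues two distinct integral curves. \qed

\end{document}
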